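\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\M}{\mathbf M}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\W}{\mathcal W}
\newcommand{\bp}{\mathbf p}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Rem}{\medskip\noindent\textbf{Remark:} }

\begin{document}

\title{Generalized $u$-Gibbs measures along typical orbits of $C^r$ maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
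Let $f$ be a $C^r$ map of a closed manifold, $1<r\leq\infty$, and let $R(f)$ be the growth rate of $\|df^n\|_\infty$. We show that volume-almost every point whose orbit expands $k$-planes at a rate greater than $R(f)/r$ has an empirical limit measure, a definite part of which disintegrates into absolutely continuous measures on unstable $k$-disks. This improves the existence theorem of Ben Ovadia and Burguet. The hypothesis is weaker, the measures are observed from almost every expanding point, arbitrary critical sets are allowed, and the constant $3k^2/(r-1)$ becomes $1/r$, which for maps and integer $r$ cannot be lowered.

As applications we obtain hyperbolic SRB measures, and absolutely continuous invariant measures with no slow recurrence assumption. We also disprove a conjecture of Burguet, by an example which shows that growth of the $k$-th singular value is not a sufficient hypothesis.
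\end{abstract}

\maketitle
\tableofcontents

\section{Introduction, main results, and steps of the proof}

\subsection{Introduction}

A chaotic system usually preserves a great many probability measures, and most of them say nothing about an orbit whose initial condition is drawn at random. For a smooth map of a manifold, ``at random'' refers to the Riemannian volume, which need not be invariant. One therefore wants to know which invariant measures describe the statistics of volume-typical orbits, and what trace of the volume they keep.

For uniformly hyperbolic attractors the answer is the measures of Sinai, Ruelle and Bowen (SRB), whose conditionals on unstable manifolds are absolutely continuous. For partially hyperbolic attractors, Pesin and Sinai \cite{PS} built $u$-Gibbs measures, which have this property along the strong unstable leaves. These are useful largely because of a second fact: the empirical measures of volume-a.e.\ point accumulate only on $u$-Gibbs measures \cite[\S11.2]{BDV}. Under non-uniform expansion, physical measures were constructed by Alves, Bonatti and Viana \cite{ABV} (see also \cite{ADLP}). For maps with critical points, \cite{ABV} requires a non-degenerate critical set and slow recurrence to it.

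Viana \cite{V} conjectured that non-zero Lyapunov exponents at almost every point should by themselves produce an SRB measure. For $C^\infty$ surface diffeomorphisms this was proved by Burguet \cite{B2} and by Buzzi, Crovisier and Sarig \cite{BCS}. In class $C^r$, Burguet needs an exponent above $R(f)/r$, where
$$R(f):=\lim_{n\to\infty}\frac1n\log^+\|df^n\|_\infty .$$
Delplanque \cite{D} proved an analogue for one-dimensional maps.

In higher dimension one positive exponent does not give an SRB measure. Ben Ovadia and Burguet \cite{BB} found the appropriate substitute, the \emph{generalized $u$-Gibbs measures}, which are averages of absolutely continuous measures on $k$-disks lying in unstable manifolds. They introduced the exponent
\begin{equation}\label{lambda}
\lambda_k(x):=\sup_{p\geq1}\limsup_{n\to\infty}\frac1n\Big(\log\|\wedge^kd_xf^n\|-\frac1p\sum_{\ell<n}\log^+\max_{1\leq i<k}\|\wedge^id_{f^\ell x}f^p\|\Big),
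\end{equation}
and proved that a $C^\infty$ diffeomorphism has such a measure as soon as $\lambda_k>0$ on a set of positive volume. For a $C^r$ diffeomorphism their condition is
\begin{equation}\label{oldthreshold}
\lambda_k>\frac{3k^2}{r-1}\max\{R(f),R(f^{-1})\}.
\end{equation}
This is the work closest to ours, and the strongest result on the question that we know of. Its reparametrization scheme has since been applied to the continuity of exponents and to measures of maximal entropy, for diffeomorphisms in \cite{BLT} and for non-invertible maps in \cite{DL}.

The theorem of \cite{BB} leaves three questions open. First, it is an existence statement, and the measure is related to individual typical orbits only when the remaining exponents are negative. Is it always observed, as $u$-Gibbs measures are? Second, does the $C^r$ threshold really grow with $k$? Third, can $\lambda_k$ be replaced by plain growth rates of exterior powers, as a conjecture in \cite{B2} suggests? We show that the answers are yes, no, and no. Our proofs do not use the results of \cite{BB}.

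\subsection{Main results}

Let $\M$ be a closed Riemannian manifold of dimension $d\geq1$ with volume $\Vol$. Let $f:\M\to\M$ be a $C^r$ map, $1<r\leq\infty$, not necessarily invertible. For finite $r$ we write $r=s+\alpha$ with $s\in\mathbb N$ and $0<\alpha\leq1$, and $C^r$ means $C^{s,\alpha}$; thus for an integer $r$ we only ask for $C^{r-1,1}$. Set
$$\gamma:=R(f)/r\qquad(\gamma:=0\text{ if }r=\infty).$$
The singular values of a linear map are denoted by $\sigma_1\geq\sigma_2\geq\cdots$. The Lyapunov exponents $\chi_i(y):=\lim_n\frac1n\log\sigma_i(d_yf^n)\in[-\infty,\infty)$ exist a.e.\ for every invariant measure. We write $\nu_x^n:=\frac1n\sum_{\ell<n}\delta_{f^\ell x}$, and $p\omega(x)$ for the set of limit points of $(\nu_x^n)_n$. The basin of $\mu$ is the set of $x$ with $\nu^n_x\to\mu$.

\subsubsection{Generalized $u$-Gibbs measures}

\begin{definition}[Expansion of $k$-planes]
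Let $1\leq k\leq d$. For a $k$-plane $H\subseteq T_x\M$ put $H_\ell:=d_xf^\ell(H)$ and
$$\kappa(x,H):=\sup_{p\geq1}\limsup_{n\to\infty}\frac1{np}\sum_{\ell<n}\log\sigma_k\big(d_{f^\ell x}f^p|_{H_\ell}\big),$$
with $\kappa(x,H):=-\infty$ if $\dim H_\ell<k$ for some $\ell$. Let $\kappa_k(x)$ be the essential supremum of $\kappa(x,\cdot)$ on the Grassmannian of $k$-planes in $T_x\M$.
\end{definition}

\Rem We have $\kappa_k\geq\lambda_k$ at every point (Lemma \ref{compare}). For each $k\geq2$ there is a $C^\infty$ diffeomorphism with $\kappa_k>0$ a.e., for which $\lambda_m<0$ a.e.\ for all $m\geq2$ (\S\ref{strict}).

\medskip
Let $\widehat\M:=\{(y_m)_{m\geq0}:f(y_{m+1})=y_m\}$ be the natural extension, with its homeomorphism $\widehat f$. Let $\widehat\mu$ denote the invariant lift of an invariant probability $\mu$. Functions on $\M$ are read on $\widehat\M$ through $y_0$. We fix an arbitrary finite $r_0\in(1,r]$, which will be the regularity of the disks.

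\begin{definition}[Generalized $u$-Gibbs measure]
An \emph{unstable $k$-disk} is a sequence $\varpi=(\varpi^m)_{m\geq0}$ of $C^{r_0}$ maps $[0,1]^k\to\M$ such that $\varpi^0$ is an embedding, $f\circ\varpi^{m+1}=\varpi^m$, and $\|d\varpi^m\|_\infty\to0$ exponentially. We regard it as a map $[0,1]^k\to\widehat\M$.

A finite measure $\nu$ on $\widehat\M$ is \emph{$k$-smooth} if $\nu\ll\int\varpi_*\Leb\,d\pi(\varpi)$ for some finite Borel measure $\pi$ on the set of unstable $k$-disks (with the product of the $C^1$ topologies). An invariant probability $\mu$ is a \emph{generalized $u$-Gibbs measure over $k$-disks} if $\widehat\mu$ is $k$-smooth.
\end{definition}

\Rem
\begin{enumerate}
\item If $f$ is a diffeomorphism then $\widehat\M=\M$, and an unstable disk lies in the Pesin unstable set of each of its points. So these measures are generalized $u$-Gibbs measures in the sense of \cite{BB}.
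\item For $k=d$ they are absolutely continuous with respect to $\Vol$.
\item For each invariant $\mu$ there is a largest set $G_k(\mu)\subseteq\widehat\M$, modulo $\widehat\mu$-null sets, on which $\widehat\mu$ is $k$-smooth. It is invariant, and almost every ergodic component in it is a generalized $u$-Gibbs measure over $k$-disks (Lemma \ref{Gk}).
\end{enumerate}

\begin{mainthm}[Main Theorem]\label{main}
Let $f$ be a $C^r$ map, $1<r\leq\infty$, and let $1\leq k\leq d$. For $\Vol$-a.e.\ $x$,
$$\kappa_k(x)-\gamma\ \leq\ \sup_{\mu\in p\omega(x)}\int_{G_k(\mu)}(\chi_k-\gamma)^+\,d\widehat\mu .$$
In particular, for $\Vol$-a.e.\ $x$ with $\kappa_k(x)>\gamma$ and every $a<\kappa_k(x)$, some $\mu\in p\omega(x)$ has a positive proportion of ergodic components which are generalized $u$-Gibbs measures over $k$-disks with $\chi_k>a$.
\end{mainthm}

\Rem
\begin{enumerate}
\item Since $\kappa_k\geq\lambda_k$, this contains the main theorem of \cite{BB} and its $C^r$ version, with $R(f)/r$ in place of the right side of \eqref{oldthreshold}.
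\item Since $\chi_k\leq R(f)$, it also bounds the proportion: for a.e.\ $x$ with $\kappa_k(x)>\gamma$,
$$\sup_{\mu\in p\omega(x)}\widehat\mu(G_k(\mu))\geq\frac{\kappa_k(x)-\gamma}{R(f)-\gamma}.$$
\item For every $k$ and every integer $r\geq2$, the theorem fails if $\gamma$ is replaced by $cR(f)$ with $c<1/r$ (\S\ref{sharp}). The examples are non-invertible. We make no claim of sharpness within diffeomorphisms, or for the bare existence of a measure.
\end{enumerate}

\subsubsection{Growth of exterior powers}

The same argument bounds the growth of $k$-volumes at a typical point. The $i$-th exponent of a limit measure contributes only where that measure is $i$-smooth.

\begin{mainthm}\label{volume}
Let $f$ be a $C^r$ map, $1<r\leq\infty$. For $\Vol$-a.e.\ $x$, every $k$, and every infinite $\mathcal N\subseteq\mathbb N$ along which $\nu_x^n$ converges to a measure $\mu$,
$$\limsup_{n\in\mathcal N}\frac1n\log\|\wedge^kd_xf^n\|\ \leq\ k\gamma+\sum_{i=1}^k\int_{G_i(\mu)}(\chi_i-\gamma)^+\,d\widehat\mu .$$
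\end{mainthm}

\subsubsection{The Viana conjecture}

\begin{mainthm}\label{basins}
Let $f$ be a $C^r$ map, $1<r\leq\infty$.
\begin{enumerate}
\item $\Vol$-a.e.\ $x$ with $\kappa_d(x)>\gamma$ is in the basin of an ergodic absolutely continuous invariant probability, all of whose exponents are at least $\kappa_d(x)$.
\item Let $f$ be a diffeomorphism and $k<d$. Consider the points $x$ such that $\kappa_k(x)>\gamma$, and $\chi_{k+1}<0$ holds $\mu$-a.e.\ for every $\mu\in p\omega(x)$. Then $\Vol$-a.e.\ such $x$ is in the basin of an ergodic hyperbolic SRB measure with exactly $k$ positive exponents, each at least $\kappa_k(x)$.
\item For $k=d-1$, the condition on $\chi_{k+1}$ in (2) may be omitted.
\end{enumerate}
\end{mainthm}

\Rem
\begin{enumerate}
\item For a $C^\infty$ map, item (1) applies to a.e.\ $x$ with
$$\liminf_n\frac1n\sum_{\ell<n}\log\|(d_{f^\ell x}f)^{-1}\|<0.$$
Nothing is assumed about the critical set or about recurrence to it. For $d=1$, compare \cite{D}.
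\item Items (2) and (3) give the basin theorems of \cite{BB} under our weaker expansion hypothesis. For surfaces they give the basin theorem of \cite{B2}, with the same threshold.
\end{enumerate}

\subsubsection{A conjecture of Burguet}

Let $\Sigma^k(x):=\limsup_n\frac1n\log\|\wedge^kd_xf^n\|$. Burguet \cite{B2} conjectured the following for $C^\infty$ diffeomorphisms (the conjecture is restated in \cite{BB}). If $\Sigma^k>\Sigma^{k-1}\geq0$ on a set of positive volume, then some ergodic measure $\nu$ satisfies
\begin{equation}\label{conj}
\begin{gathered}
\nu\text{ has $k$ or more positive exponents,}\\
\text{and the $k$ smallest of them add up to at most }h_\nu(f).
\end{gathered}
\end{equation}
The case $k=1$ follows from \cite{BB}. All other cases are false.

\begin{mainthm}\label{counter}
For every $k\geq2$ there is a $C^\infty$ diffeomorphism $f$ of a closed manifold of dimension $2k+4$ such that:
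\begin{enumerate}
\item for $\Vol$-a.e.\ $x$ and all $i\leq k$, $\lim_n\frac1n\log\sigma_i(d_xf^n)$ exists and is positive, so that $\Sigma^k(x)>\Sigma^{k-1}(x)>0$;
\item no ergodic measure satisfies \eqref{conj}, and there is no generalized $u$-Gibbs measure over $k$-disks.
\end{enumerate}
\end{mainthm}

In particular, $\kappa_k$ cannot be replaced in Theorem \ref{main} by the growth rate of $\sigma_k(d_xf^n)$.

\subsection{Steps of the proof}

We take two ideas from \cite{BB}: to describe the iterates of a disk by a tree of charts, and to pass to the limit in a compact space of possibly degenerate charts. In \cite{BB} the Jacobian of $f^n$ along the disk has bounded distortion on every chart, and keeping it so is the main source of the constant in \eqref{oldthreshold}. We do not control this Jacobian at all.

\begin{enumerate}
\item \textbf{A subdivision up to measure zero (\S\ref{secsub}).} As in Yomdin's work \cite{Y1}, Taylor's formula reduces one step of the dynamics to a polynomial map. In place of the Yomdin--Gromov algebraic lemma we use a Whitney decomposition away from the zeros of one minor. It has infinitely many pieces, but the changes of parameter have bounded distortion and are, on average, no smaller than necessary. Parametrizing away from a singular locus is in the spirit of \cite{Y2}.

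\item \textbf{A law of large numbers in the parameter cube (\S\ref{sectree}).} Given the current chart, the parameter of a random point has bounded density. This survives in the empirical limits along almost every orbit, much as it does for $u$-Gibbs measures \cite[\S11.2]{BDV}. The limit measure is therefore $i$-smooth wherever the limit chart has rank at least $i$.

\item \textbf{The rank of the limit charts (\S\ref{secrank}).} We follow the singular values of the chart at the point itself. The smallest one loses only $R(f)/r$ per unit of time to the subdivision, whatever $k$ is, unless it reaches its maximal size. Faster expansion thus forces rank $k$ in the limit.

\item \textbf{Basins (\S\ref{secbasins}).} Here we follow the argument of \cite{B2,BB}, which combines density points with the absolute continuity of stable manifolds.
\end{enumerate}
The examples are in \S\ref{secex}.

\section{Setup and definitions}

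\subsection{Exponents along a plane}

Fix $k$. For a linear map $A$ defined on a $k$-dimensional Euclidean space and $1\leq j\leq k$, let
$$J_j(A):=\sigma_j(A)\cdots\sigma_k(A).$$
So $J_1$ is the Jacobian and $J_k=\sigma_k$. Since $J_j(A)$ is the smallest singular value of $\wedge^{k-j+1}A$, for injective $A$ we have
\begin{equation}\label{super}
J_j(BA)\geq J_j(B|_{\operatorname{Im}A})\,J_j(A).
\end{equation}
Put
$$\kappa^j_{p,n}(x,H):=\frac1{np}\sum_{\ell<n}\log J_j\big(d_{f^\ell x}f^p|_{H_\ell}\big).$$
If some $H_\ell$ has dimension less than $k$, we call $(x,H)$ \emph{degenerate} and set all these numbers equal to $-\infty$. Thus $\kappa=\sup_p\limsup_n\kappa^k_{p,n}$.

\begin{lemma}\label{multiple}
If $p$ divides $q$, then $(n-q)\kappa^j_{q,n-q}\geq n\kappa^j_{p,n}-O(1)$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Assume $(x,H)$ is non-degenerate, and let $a_p(\ell):=\log J_j(df^p|_{H_\ell})$. By \eqref{super},
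$$\sum_{\ell<n-q}a_q(\ell)\geq\sum_{0\leq i<q/p}\ \sum_{\ell<n-q}a_p(\ell+ip).$$
Each inner sum is $\sum_{\ell<n}a_p(\ell)$ with $q$ terms removed, and $a_p$ is bounded above. Divide by $q$.
\end{proof}

\begin{lemma}\label{compare}
Every full measure set of $k$-planes in $T_x\M$ contains a finite subset $\mathcal H$ such that, for some $C>0$ and all $n$,
\begin{equation}\label{span}
\|\wedge^kd_xf^n\|\leq C\max_{H\in\mathcal H}J_1(d_xf^n|_H).
\end{equation}
Moreover, $\lambda_k(x)\leq\kappa_k(x)$ for every $x$.
\end{lemma}

\begin{proof}
A set of full measure is dense, so its Pl\"ucker vectors span $\wedge^kT_x\M$. A basis chosen among them gives \eqref{span}.

Fix $p$ and let $b:=\log^+\max_{1\leq i<k}\|\wedge^idf^p\|$, with $b=0$ if $k=1$. For non-degenerate $(x,H)$ put $u_n:=\log J_1(d_xf^n|_H)$. Then
$$\log\sigma_k(df^p|_{H_\ell})\geq u_{\ell+p}-u_\ell-b(f^\ell x).$$
Sum over $\ell<n-p$. As the increments of $u_n$ are bounded above, we get
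$$(n-p)\kappa^k_{p,n-p}(x,H)\geq u_n-\frac1p\sum_{\ell<n}b(f^\ell x)-O(1).$$
Now take $\mathcal H$ inside $\{H:\kappa(x,H)\leq\kappa_k(x)\}$ and use \eqref{span}. Degenerate planes do not contribute to \eqref{span} for large $n$.
\end{proof}

\subsection{The smooth part of an invariant measure}

The class of $k$-smooth measures is closed under countable sums of finite total mass, and under passing to absolutely continuous measures. It is also preserved by $\widehat f^{-1}$, because $(\varpi^{m+1})_{m\geq0}$ is an unstable disk whenever $\varpi$ is.

\begin{lemma}\label{Gk}
Let $\mu$ be an invariant probability. There is an $\widehat f$-invariant Borel set $G_k(\mu)$ such that $\widehat\mu|_{G_k(\mu)}$ is $k$-smooth and every $k$-smooth $\nu\ll\widehat\mu$ is carried by $G_k(\mu)$. The ergodic component of $\widehat\mu$-a.e.\ point of $G_k(\mu)$ is $k$-smooth.
\end{lemma}

\begin{proof}
The Borel sets on which $\widehat\mu$ is $k$-smooth are closed under countable unions. Hence there is one, $G$, which contains all the others modulo null sets. If $\nu\ll\widehat\mu$ is $k$-smooth, then $\{d\nu/d\widehat\mu>0\}$ is one of these sets, so $G$ carries $\nu$. The set $\widehat f^{-1}G$ is another, so $G$ is invariant after a change on a null set.

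Suppose $\widehat\mu(G)>0$. Write the normalized restriction of $\widehat\mu$ to $G$ as $\int\mu_\varpi\,d\pi(\varpi)$, where $\pi$ and $\mu_\varpi\ll\varpi_*\Leb$ are probabilities. Let $e(\widehat y)$ be the limit of the empirical measures of $\widehat y$ under $\widehat f^{-1}$. It exists a.e.\ and is the ergodic component of $\widehat y$. Backward orbits on an unstable disk are mutually asymptotic, so $e$ is defined and constant on $\pi$-a.e.\ disk. Disintegrate $\pi=\int\pi_e\,d\tau(e)$ over this constant. For $\tau$-a.e.\ $e$, the measure $\int\mu_\varpi\,d\pi_e$ is $k$-smooth and is carried by $\{\widehat y:e(\widehat y)=e\}$. By uniqueness of disintegration it equals $e$.
\end{proof}

\section{Subdividing a chart}\label{secsub}

In the constructions of \S\S\ref{secsub}--\ref{secrank} the number $r=s+\alpha$ is finite. If $f$ is $C^\infty$, then $r$ stands for any integer with $r\geq r_0$.

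\medskip
\noindent\textbf{Notation:} We embed $\M$ isometrically in some $\R^{\bar d}$, and write $Q:=[0,1]^k$. In this section $C$ denotes constants which depend only on $r,k,\bar d$. For a map $F$ on a convex set, let
$$\|F\|_r:=\max\{\|dF\|_\infty,\dots,\|d^sF\|_\infty,[d^sF]_\alpha\},$$
where $[\,\cdot\,]_\alpha$ is the H\"older constant. By the chain rule, if $G$ is defined on $Q$ and $\|G\|_r\leq1$, then
\begin{equation}\label{chain}
\|F\circ G\|_r\leq C\|F\|_r\|G\|_r .
\end{equation}

\begin{definition}
A \emph{subdivision} is a countable family of $C^\infty$ embeddings $\phi:Q\to Q$ such that the sets $\phi(\operatorname{int}Q)$ are pairwise disjoint and their union has full measure.
\end{definition}

\begin{prop}\label{step}
There is $C_*=C_*(r,k,\bar d)$ with the following property. Let $g:\M\to\M$ be $C^r$, and let $L:=\max\{1,\|dg\|_\infty\}$ and $N:=\lceil L^{1/r}\rceil$. There is $\epsilon\in(0,1]$ such that every $\omega:Q\to\M$ with $\|\omega\|_r\leq\epsilon$ admits a subdivision $\Phi(\omega)$ and numbers $\zeta_\phi\geq0$, $\phi\in\Phi(\omega)$, which satisfy:
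\begin{enumerate}
\item $\|g\circ\omega\circ\phi\|_r\leq\epsilon$;
\item $\|d\phi\|_\infty\leq\frac12$, $\Lip(\log|\det d\phi|)\leq1$, and $\|F\circ\phi\|_r\leq\frac12\|F\|_r$ for all $F:Q\to\R^{\bar d}$;
\item for all $t\in Q$ and $1\leq i\leq k$,
$$\frac{\sigma_i(d_t(g\circ\omega\circ\phi))}{\epsilon}\geq e^{-\zeta_\phi}\min\Big\{1,\frac{\sigma_i(d_{\phi(t)}(g\circ\omega))}{\epsilon N}\Big\};$$
\item $\sum_\phi\Leb(\phi(Q))\,\zeta_\phi^2\leq C_*$.
\end{enumerate}
\end{prop}

The proposition is a consequence of the following statement on polynomials, whose constants do not depend on the size of the coefficients.

\begin{lemma}\label{poly}
For every $\tau\in(0,1)$ there is $C_\tau=C_\tau(r,k,\bar d)$ with the following property. Let $P:\R^k\to\R^{\bar d}$ be a polynomial map of degree at most $s$, and let $\Gamma(t):=(t,P(t))$. There are a subdivision $\{\phi\}$ and numbers $\eta_\phi\in(0,1]$ such that
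\begin{enumerate}
\item $\|\Gamma\circ\phi\|_r\leq\tau$ and $\Lip(\log|\det d\phi|)\leq1$;
\item $|d_t(\Gamma\circ\phi)v|\geq\eta_\phi|v|$ for all $t\in Q$ and $v\in\R^k$;
\item $\sum_\phi\Leb(\phi(Q))(\log\eta_\phi)^2\leq C_\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{step} assuming Lemma \ref{poly}]
Extend $g$ to a neighborhood of $\M$ by composing it with the nearest point projection. Since $r>1$, for small $\epsilon$ and all $y\in\M$ the map $v\mapsto\epsilon^{-1}g(y+\epsilon v)$ has $\|\cdot\|_r\leq2L$ on the ball $|v|\leq\sqrt k$. Take $y=\omega(0)$ and compose with $(\omega-y)/\epsilon$. By \eqref{chain}, $\|g\circ\omega\|_r\leq CL\epsilon$.

Cut $Q$ into $N^k$ equal cubes. Let $a$ be the homothety from $Q$ onto one of them, and let $F_a:=\epsilon^{-1}g\circ\omega\circ a$. Then $[d^sF_a]_\alpha\leq CLN^{-r}\leq C$. Hence the Taylor polynomial $P$ of $F_a$ at $0$, of degree $s$, satisfies
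\begin{equation}\label{taylor}
\|F_a-P\|_r\leq C.
\end{equation}
Apply Lemma \ref{poly} to $P$, obtaining maps $\phi'$. Let $\Phi(\omega)$ consist of all the maps $\phi=a\circ\phi'$. We have $\|\phi\|_r\leq\|\phi'\|_r\leq\tau$, and $\|F_a\circ\phi'\|_r\leq\tau+C\tau$ by \eqref{chain} and \eqref{taylor}. So (1) and (2) hold for a small $\tau$ which depends only on $r,k,\bar d$.

For (3), let $A:=d_{\phi'(t)}F_a=(\epsilon N)^{-1}d_{\phi(t)}(g\circ\omega)$, $B:=d_t\phi'$ and $T:=(I+A^*A)^{1/2}$. Since $\|A-d_{\phi'(t)}P\|\leq C$, Lemma \ref{poly}(2) gives
$$\eta_{\phi'}^2|v|^2\leq C\big(|Bv|^2+|ABv|^2\big)=C|TBv|^2 .$$
The singular values of $AT^{-1}$ are $\sigma_i(A)/\sqrt{1+\sigma_i(A)^2}$. Therefore
$$\sigma_i(AB)\geq\sigma_i(AT^{-1})\,\sigma_k(TB)\geq C^{-1}\eta_{\phi'}\min\{1,\sigma_i(A)\}.$$
This is (3) with $\zeta_\phi:=\log(C/\eta_{\phi'})$, where we take $C\geq1$. Item (4) follows by averaging Lemma \ref{poly}(3) over $a$.
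\end{proof}

\begin{proof}[Proof of Lemma \ref{poly}]
\textbf{Step 1: coordinates on the graph.} Among the $k\times k$ minors of $d\Gamma$, choose one, $\Delta$, for which $\sup_Q|\Delta|$ is largest. This supremum is at least $1$. We have $\Delta=\det dY$, where $Y:\R^k\to\R^k$ consists of $k$ components of $\Gamma$. Put
$$\delta:=\frac{\Delta}{\sup_Q|\Delta|},\qquad w(t):=\min\{|\delta(t)|,\operatorname{dist}(t,\partial Q)\},\qquad U:=\{t\in Q:w(t)>0\}.$$
Then $Y$ is a local diffeomorphism on $U$.

Call a polynomial \emph{bounded} if its degree and its supremum norm on $Q$ are at most $C$. By equivalence of norms in finite dimension, derivatives of bounded polynomials are bounded. In particular $w$ is $C_1$-Lipschitz for some $C_1=C_1(r,k,\bar d)\geq1$.

The Remez inequality of \cite{BG} states that a polynomial $q$ of degree at most $m$ with $\sup_Q|q|=1$ satisfies $\Leb\{t\in Q:|q(t)|\leq u\}\leq4k\,u^{1/m}$. Applied to $\delta$, it gives
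\begin{equation}\label{remez}
\int_Q(\log w)^2\,dt\leq C.
\end{equation}

Let $\psi$ be a local inverse of $Y$ with values in $U$. By Cramer's rule, each entry of $d\Gamma\,(dY)^{-1}$ is zero or, up to sign, a minor of $d\Gamma$ divided by $\Delta$. By the choice of $\Delta$, each first order partial derivative of a component of $\Gamma\circ\psi$ is thus of the form $(q/\delta)\circ\psi$ with $q$ bounded. This includes the components of $\psi$ itself. By induction and the chain rule, the partial derivatives of order $m\leq s+1$ have the form $(q/\delta^{2m-1})\circ\psi$ with $q$ bounded. Hence, pointwise,
\begin{equation}\label{derivs}
\|d^m(\Gamma\circ\psi)\|\leq C\,(w\circ\psi)^{1-2m},\qquad1\leq m\leq s+1 .
\end{equation}

\medskip
\noindent\textbf{Step 2: cells.} Fix a small $c\in(0,1)$. A \emph{cell} is a continuous map $\psi:S\to U$, where $S\subset\R^k$ is a closed dyadic cube of side $\eta$, such that
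$$Y\circ\psi=\mathrm{Id}_S\quad\text{and}\quad\eta\leq c\min_S(w\circ\psi)^2 .$$
A cell agrees near each point with a local inverse of $Y$, so it is a smooth embedding. Let $\phi$ be its composition with the homothety $Q\to S$, and let $\eta_\phi:=\eta$.

By \eqref{derivs}, $\|d^m(\Gamma\circ\phi)\|\leq Cc$ for $1\leq m\leq s+1$. Next, $|\det d\phi|=\eta^k/|\Delta\circ\phi|$, and the gradient of $\log|\delta\circ\phi|$ is at most $C\eta\,(w\circ\phi)^{-2}\leq Cc$. So (1) holds if $c$ is small in terms of $\tau,r,k,\bar d$. Item (2) holds because $d(Y\circ\phi)=\eta I$.

\medskip
\noindent\textbf{Step 3: almost every point lies in a large cell.} Let $t\in U$. The closed ball of radius $w(t)/(2C_1)$ about $t$ lies in $U$. On it $w\geq w(t)/2$, and so $\|(dY)^{-1}\|\leq C/w(t)$. Consequently there is $c_1=c_1(r,k,\bar d)>0$ such that, for $|v|\leq c_1w(t)^2$, the solution of
$$\dot z=(d_zY)^{-1}v,\qquad z(0)=t,$$
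stays in this ball up to time $1$. Then $Y(t)+v\mapsto z(1)$ is a continuous right inverse of $Y$.

Assume $c\sqrt k\leq c_1$, and restrict this inverse to a dyadic cube $S\ni Y(t)$ whose side lies in $(cw(t)^2/8,\,cw(t)^2/4]$. We obtain a cell $\psi$ with $t\in\psi(S)$. For a.e.\ $t$ no coordinate of $Y(t)$ is a dyadic rational, and then $t\in\psi(\operatorname{int}S)$.

\medskip
\noindent\textbf{Step 4: maximal cells.} Sides are at most $1$, so every cell is a restriction of a maximal cell. Suppose that $\psi(y)=\psi'(y')$ for two cells and interior points $y,y'$ of their cubes. Applying $Y$ gives $y=y'$, so one cube contains the other. On the smaller cube the set $\{\psi=\psi'\}$ is non-empty and closed, and it is open because $Y$ is locally injective. So one cell is a restriction of the other.

It follows from this and Step 3 that the maximal cells give a subdivision, and that $\eta_\phi\geq cw(t)^2/8$ for a.e.\ $t\in\phi(Q)$. Now (3) follows from \eqref{remez}.
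\end{proof}

\section{The tree of charts and its empirical measures}\label{sectree}

\subsection{The tree}

Fix $p\geq1$, and let $N$, $\epsilon$ and $\Phi(\cdot)$ be given by Proposition \ref{step} for $g=f^p$. Call a smooth embedding $\iota:Q\to\M$ \emph{small} if $\|f^\ell\circ\iota\|_r\leq\epsilon$ for $0\leq\ell<p$. Cutting $Q$ into small cubes shows that every smoothly embedded $k$-cube is a finite union of images of small embeddings.

Fix a small $\iota$. Define subdivisions $\Theta_\ell$ by $\Theta_\ell:=\{\mathrm{Id}\}$ for $\ell<p$, and
$$\Theta_{\ell+p}:=\{\theta\circ\phi:\ \theta\in\Theta_\ell,\ \phi\in\Phi(f^\ell\circ\iota\circ\theta)\}.$$
This makes sense because, by induction, $\|f^\ell\circ\iota\circ\theta\|_r\leq\epsilon$ for all $\theta\in\Theta_\ell$. There is one tree for each residue class modulo $p$.

We regard $(Q,\Leb)$ as a probability space. For a.e.\ $t\in Q$ and every $\ell$ there are unique $\theta_\ell\in\Theta_\ell$ and $t_\ell\in\operatorname{int}Q$ with $t=\theta_\ell(t_\ell)$. Write
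$$x:=\iota(t),\qquad\theta_{\ell+p}=\theta_\ell\circ\phi_\ell,\qquad\zeta_\ell:=\zeta_{\phi_\ell},$$
so that $t_\ell=\phi_\ell(t_{\ell+p})$. Let $\F_\ell$ be the $\sigma$-algebra generated by $\theta_\ell$. Then $\F_\ell\subseteq\F_{\ell+p}$. The constants
$$K:=e^{2\sqrt k},\qquad C_0:=\sqrt{KC_*}$$
do not depend on $p$.

\begin{lemma}\label{density}
Conditionally on $\F_\ell$, the variable $t_\ell$ has a density with values in $[K^{-1},K]$. Almost surely, $\limsup_n\frac1n\sum_{\ell<n}\zeta_\ell\leq C_0$.
\end{lemma}

\begin{proof}
The density is proportional to $|\det d\theta_\ell|$. By Proposition \ref{step}(2),
$$\Lip(\log|\det d\theta_{\ell+p}|)\leq\tfrac12\Lip(\log|\det d\theta_\ell|)+1,$$
so these Lipschitz constants are at most $2$. This proves the first claim.

With Proposition \ref{step}(4) it gives $\E[\zeta_\ell^2|\F_\ell]\leq C_0^2$, and hence $\E[\zeta_\ell|\F_\ell]\leq C_0$. Along a residue class, the variables $\zeta_\ell-\E[\zeta_\ell|\F_\ell]$ are martingale differences bounded in $L^2$. So their averages tend to $0$ almost surely.
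\end{proof}

\subsection{Charts with a past}

By \eqref{chain}, applied to extensions of the maps $f^i$ to $\R^{\bar d}$, there is $B\geq1$ such that $\|f^i\circ\omega\|_r\leq B\|\omega\|_r$ whenever $0\leq i<p$ and $\|\omega\|_r\leq\epsilon$.

\begin{definition}
Let $\W$ be the space of sequences $\omega=(\omega^m)_{m\geq0}$ of maps $Q\to\M$ with
$$\|\omega^0\|_r\leq\epsilon\quad\text{and}\quad\|\omega^m\|_r\leq B2^{-m/p},$$
endowed with the product of the $C^1$ topologies. Let $\W_\infty\subseteq\W$ be the closed subset where $f\circ\omega^{m+1}=\omega^m$ for all $m$. Define $\ev:\W_\infty\times Q\to\widehat\M$ by $\ev(\omega,t):=(\omega^m(t))_m$.

For an invariant probability $\mu$, let $\mathcal P(\mu)$ be the set of probabilities $\bp$ on $\W_\infty\times Q$ such that
$$\ev_*\bp=\widehat\mu\quad\text{and}\quad\bp\leq K\,\bp'\otimes\Leb,$$
where $\bp'$ is the marginal of $\bp$ on $\W_\infty$.
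\end{definition}

\Rem Since $r>1$, the space $\W$ is compact and metrizable. The equality $\ev_*\bp=\widehat\mu$ says that $\omega^m(t)$ has law $\mu$ for every $m$. Hence the set of pairs $(\mu,\bp)$ with $\bp\in\mathcal P(\mu)$ is compact. None of these objects depends on $\iota$.

\medskip
Define an $\F_\ell$-measurable sequence $\omega_\ell=(\omega_\ell^m)_m$ by
$$\omega_\ell^m:=f^{\ell-m}\circ\iota\circ\theta_\ell\qquad\text{for }m\leq p\lfloor\ell/p\rfloor,$$
and let $\omega^m_\ell$ be a fixed constant map for larger $m$. In the first case, with $u:=\lceil m/p\rceil$,
$$\omega_\ell^m=f^{up-m}\circ\omega^0_{\ell-up}\circ\phi_{\ell-up}\circ\cdots\circ\phi_{\ell-p}.$$
Proposition \ref{step}(2) gives $\|\omega_\ell^m\|_r\leq B2^{-u}$. Thus $\omega_\ell\in\W$, and we may set
$$\bp_n:=\frac1n\sum_{\ell<n}\delta_{(\omega_\ell,t_\ell)} .$$

\begin{prop}\label{lln}
The following holds for a.e.\ $t$. If $\bp_n\to\bp$ and $\nu_x^n\to\mu$ along a subsequence, then $\bp\in\mathcal P(\mu)$.
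\end{prop}

\begin{proof}
For fixed $m$ and all large $\ell$ we have $f\circ\omega_\ell^{m+1}=\omega_\ell^m$ and $\omega_\ell^m(t_\ell)=f^{\ell-m}x$. So $\bp$ is carried by $\W_\infty\times Q$, and $\ev_*\bp=\widehat\mu$.

Let $h\geq0$ be continuous on $\W$, and let $\psi\geq0$ be Lipschitz on $Q$. The variables
$$\xi_\ell:=h(\omega_\ell)\big(\psi(t_\ell)-\E[\psi(t_\ell)|\F_\ell]\big)$$
are uniformly bounded, and $\E[\xi_\ell|\F_\ell]=0$. On an atom of $\F_{\ell+up}$ the point $t_\ell$ stays in a set of diameter at most $\sqrt k\,2^{-u}$. So $\xi_\ell$ is within $O(2^{-u})$ of an $\F_{\ell+up}$-measurable function, and
$$|\E[\xi_\ell\,\xi_{\ell+up}]|=O(2^{-u}).$$
Treating each residue class separately, we obtain $\E[(\sum_{\ell<n}\xi_\ell)^2]=O(n)$. By Chebyshev's inequality and the Borel--Cantelli lemma, $\frac1n\sum_{\ell<n}\xi_\ell\to0$ almost surely along the squares. Since the $\xi_\ell$ are bounded, the same holds along all $n$.

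By Lemma \ref{density}, $\E[\psi(t_\ell)|\F_\ell]\leq K\int\psi\,d\Leb$. So almost surely every limit point $\bp$ satisfies
$$\int h\otimes\psi\,d\bp\leq K\int h\,d\bp'\int\psi\,d\Leb .$$
Let $h$ and $\psi$ run through countable dense families. By partitions of unity, every non-negative continuous function on $\W\times Q$ is a uniform limit of finite sums of such products. Hence $\bp\leq K\bp'\otimes\Leb$.
\end{proof}

\subsection{Smooth conditionals}

\begin{lemma}\label{rank}
Let $\bp\in\mathcal P(\mu)$ and $1\leq i\leq k$. For $\bp$-a.e.\ $(\omega,t)$ with $\rk d_t\omega^0\geq i$, we have $\ev(\omega,t)\in G_i(\mu)$.
\end{lemma}

\begin{proof}
Choose $i$ of the $k$ coordinates, and write $t=(t',t'')$ accordingly, with $t'\in[0,1]^i$. Choose also a cube $S\subseteq[0,1]^i$ with rational vertices. Let $Z$ be the Borel set of $(\omega,t)$ such that $t'\in S$ and $\omega^0(\cdot,t'')|_S$ is an embedding.

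For such $(\omega,t'')$, the sequence $(\omega^m(\cdot,t'')|_S)_m$ is an unstable $i$-disk, after rescaling $S$. By Fubini's theorem, $\ev_*((\bp'\otimes\Leb)|_Z)$ is $i$-smooth, and therefore so is $\ev_*(\bp|_Z)$. The latter measure is at most $\widehat\mu$, so by Lemma \ref{Gk} it is carried by $G_i(\mu)$. Finally, the countably many sets $Z$ cover $\{\rk d_t\omega^0\geq i\}$.
\end{proof}

\section{Expansion and the rank of the limit charts}\label{secrank}

For $1\leq i\leq k$, consider the continuous function on $\W\times Q$
$$\Psi_i(\omega,t):=\log^+\frac{\sigma_i(d_t(f^p\circ\omega^0))}{\epsilon N}.$$
It vanishes where $\rk d_t\omega^0<i$. Since $\|d\omega^0\|\leq\epsilon$, Lemma \ref{rank} gives
\begin{equation}\label{psi}
\int\Psi_i\,d\bp\leq\int_{G_i(\mu)}\log^+\frac{\sigma_i(df^p)}N\,d\widehat\mu\qquad\text{for all }\bp\in\mathcal P(\mu).
\end{equation}

\begin{lemma}\label{telescope}
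Let $\iota$ be small. For a.e.\ $t$, with $x=\iota(t)$ and $H=\operatorname{Im}d_t\iota$, and for $1\leq j\leq k$,
$$p\,\kappa^j_{p,n}(x,H)\leq\sum_{i=j}^k\Big(\log N+C_0+\int\Psi_i\,d\bp_n\Big)+o(1)\qquad(n\to\infty).$$
\end{lemma}

\begin{proof}
We may assume that $(x,H)$ is non-degenerate. Then $A_\ell:=\epsilon^{-1}d_{t_\ell}\omega^0_\ell$ is injective, its image is $H_\ell$, and $\|A_\ell\|\leq1$. Since $\log\min\{1,b\}=\log b-\log^+b$, Proposition \ref{step}(3) reads
$$\log\sigma_i(A_{\ell+p})\geq\log\sigma_i(d_{f^\ell x}f^p\,A_\ell)-\log N-\zeta_\ell-\Psi_i(\omega_\ell,t_\ell).$$
Add these inequalities for $i=j,\dots,k$, and use \eqref{super}:
$$\log J_j(df^p|_{H_\ell})\leq\log\frac{J_j(A_{\ell+p})}{J_j(A_\ell)}+\sum_{i=j}^k\big(\log N+\zeta_\ell+\Psi_i(\omega_\ell,t_\ell)\big).$$
Now sum over $\ell<n$. The first terms on the right telescope. Because $J_j(A_\ell)\leq1$, their sum is at most $-\sum_{\ell<p}\log J_j(A_\ell)$, which is finite and independent of $n$. Divide by $n$ and apply Lemma \ref{density}.
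\end{proof}

\begin{theorem}[Main estimate]\label{estimate}
Let $f$ be $C^r$, $1<r\leq\infty$. For Lebesgue-a.e.\ $(x,H)$ in the bundle of $k$-planes, all $p\geq1$ and $1\leq j\leq k$, and every infinite $\mathcal N$ along which $\nu_x^n\to\mu$,
$$\limsup_{n\in\mathcal N}\kappa^j_{p,n}(x,H)\leq\sum_{i=j}^k\Big(\gamma+\int_{G_i(\mu)}(\chi_i-\gamma)^+\,d\widehat\mu\Big).$$
\end{theorem}

\begin{proof}
Suppose first that $r<\infty$, and fix $p$ and $j$. Let $\mathcal K$ be the set of pairs $(\mu,a)$, with $\mu$ invariant and $a\in[-\infty,\infty)$, such that
$$pa\leq\sum_{i=j}^k\Big(\log N+C_0+\int\Psi_i\,d\bp\Big)\quad\text{for some }\bp\in\mathcal P(\mu).$$
This set is compact. Hence the set $X$ of those $(x,H)$ for which all limit points of $(\nu_x^n,\kappa^j_{p,n}(x,H))_n$ lie in $\mathcal K$ is Borel.

By Proposition \ref{lln} and Lemma \ref{telescope}, for each smooth $k$-disk $D$ we have $(x,T_xD)\in X$ for a.e.\ $x\in D$. Apply this, in local coordinates, to the affine disks parallel to a given plane, and then let the plane vary. By Fubini's theorem, $X$ has full measure.

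Take $(x,H)$ in the intersection of these sets over all $p$ and $j$. Let $q$ be a multiple of $p$, and let $N_q$ be the number $N$ attached to $f^q$. Along $\mathcal N$ we also have $\nu_x^{n-q}\to\mu$. By Lemma \ref{multiple}, and by \eqref{psi} for $f^q$,
\begin{align*}
\limsup_{n\in\mathcal N}\kappa^j_{p,n}&\leq\limsup_{n\in\mathcal N}\kappa^j_{q,n-q}\\
&\leq\sum_{i=j}^k\Big(\frac{\log N_q+C_0}q+\int_{G_i(\mu)}\frac1q\log^+\frac{\sigma_i(df^q)}{N_q}\,d\widehat\mu\Big).
\end{align*}
Let $q\to\infty$. Then $\frac1q\log N_q\to R(f)/r$, while $C_0$ stays fixed. The integrands are uniformly bounded and converge a.e.\ to $(\chi_i-R(f)/r)^+$. This proves the theorem for finite $r$.

If $f$ is $C^\infty$, apply the result to every integer $r\geq r_0$ and let $r\to\infty$. The sets $G_i(\mu)$ depend on $r_0$, but not on $r$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{volume}]
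For a.e.\ $x$, Theorem \ref{estimate} holds for a.e.\ $H\subseteq T_x\M$. Take $j=k$. For each $p$, choose $\mathcal N$ along which $\kappa^k_{p,n}(x,H)$ tends to its upper limit and $\nu_x^n$ converges. Taking the supremum over $p$, and then the essential supremum over $H$, gives the inequality of Theorem \ref{main}. If $\gamma\leq a<\kappa_k(x)$, it forces $\widehat\mu(G_k(\mu)\cap\{\chi_k>a\})>0$ for some $\mu\in p\omega(x)$. The last assertion of Theorem \ref{main} then follows from Lemma \ref{Gk}.

For Theorem \ref{volume} take $j=p=1$. For non-degenerate $(x,H)$ we have $\kappa^1_{1,n}(x,H)=\frac1n\log J_1(d_xf^n|_H)$, and we conclude by \eqref{span}.
\end{proof}

\section{Basins and the Viana conjecture}\label{secbasins}

We use standard Pesin theory for $C^{1+\alpha}$ diffeomorphisms \cite{BP}. The absolute continuity theorem \cite[\S8.6]{BP} is needed in the following form.

\begin{itemize}
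\item[(AC)] Let $D$ be a $C^1$ $k$-disk, and let $Z\subset\operatorname{int}D$ be a compact set of positive volume in $D$. Suppose that $Z$ lies in a Pesin block of stable dimension $d-k$, and that $D$ is transverse to the stable spaces along $Z$. Then there is $c>0$ such that the union of the local stable manifolds of the points of $Z$ meets every disk sufficiently $C^1$-close to $D$ in a set of volume at least $c$.
\end{itemize}

\begin{lemma}\label{srb}
Let $f$ be a diffeomorphism, and let $\nu$ be an ergodic generalized $u$-Gibbs measure over $k$-disks, $k<d$. Then $\chi_k(\nu)>0$. If $\chi_{k+1}(\nu)\leq0$, then $\nu$ is an SRB measure. If $k=d-1$, then $\chi_d(\nu)<0$.
\end{lemma}

\begin{proof}
Some Oseledets regular point of $\nu$ lies on an unstable $k$-disk, and the tangent vectors of this disk contract exponentially in the past. So $\chi_k>0$.

If $\chi_{k+1}\leq0$, the unstable manifolds have dimension $k$. Take a measurable partition subordinate to them. Each leaf contains countably many atoms of positive leaf volume. So the singular parts of the conditionals of $\nu$ are carried by a Borel set $Z$ of regular points which meets every leaf in a set of zero $k$-volume. An unstable $k$-disk which meets $Z$ lies in one leaf, so it meets $Z$ in a set of zero volume. Hence $\nu(Z)=0$, and $\nu$ is SRB.

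Let $k=d-1$. An ergodic measure with only positive exponents is carried by a periodic orbit, whereas $\nu$ has no atoms. So $\chi_d\leq0$ and $\nu$ is SRB. Its entropy is then the sum of its positive exponents \cite{LS}, which is positive. Ruelle's inequality for $f^{-1}$ gives $\chi_d<0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{basins}]
In case (1) put $k=d$. Let $\mathcal E$ be the set of ergodic generalized $u$-Gibbs measures over $k$-disks which, if $k<d$, satisfy $\chi_{k+1}<0$. They are absolutely continuous if $k=d$, and hyperbolic SRB measures with $k$ positive exponents if $k<d$. Their basins therefore have positive volume, so $\mathcal E$ is countable. The union $\mathcal B$ of these basins is Borel, and $f^{-1}\mathcal B=\mathcal B$.

It suffices to show that a.e.\ point satisfying the hypotheses lies in $\mathcal B$. The bound on the exponents then follows from Theorem \ref{main}, because $p\omega(x)$ consists of one ergodic measure.

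Suppose instead that the points which satisfy the hypotheses and lie outside $\mathcal B$ do not form a null set. Their set is co-analytic, hence Lebesgue measurable, so it contains a Borel set $X$ of positive volume. By Fubini's theorem there are a smooth disk $D$, an integer $p_0$ and a number $a>\gamma$ such that $\limsup_n\kappa^k_{p_0,n}(x,T_xD)>a$ on a set $X'\subseteq X\cap D$ of positive volume in $D$. Choose a multiple $p$ of $p_0$ with $\log N+C_0<pa$; if $f$ is $C^\infty$, first choose $r$ with $R(f)/r<a$. By Lemma \ref{multiple}, $\limsup_n\kappa^k_{p,n}>a$ on $X'$. Take a small $\iota:Q\to D$ with $\Leb(\iota^{-1}X')>0$.

We have $(\omega^0_\ell)^{-1}\mathcal B=\theta_\ell^{-1}\iota^{-1}\mathcal B$, and the diameters of the atoms of $\F_\ell$ tend to $0$. By Lemma \ref{density} and martingale convergence along each residue class, for a.e.\ $t\in\iota^{-1}X'$,
\begin{equation}\label{tozero}
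\Leb\big((\omega^0_\ell)^{-1}\mathcal B\big)\leq K\,\Leb(\iota^{-1}\mathcal B\,|\,\F_\ell)(t)\xrightarrow[\ell\to\infty]{}0 .
\end{equation}
Fix such a $t$ for which Proposition \ref{lln} and Lemma \ref{telescope} also hold. They give $\mu\in p\omega(x)$ and a limit point $\bp\in\mathcal P(\mu)$ of $(\bp_n)_n$ with $\int\Psi_k\,d\bp>0$. So the chart has rank $k$ on a set of positive $\bp$-measure.

By Lemma \ref{rank}, $\ev$ sends almost all of that set into $G_k(\mu)$. Almost every ergodic component in $G_k(\mu)$ belongs to $\mathcal E$; this follows from Lemma \ref{Gk}, together with the hypothesis in case (2) and Lemma \ref{srb} in case (3). Since $\bp\leq K\bp'\otimes\Leb$, we can therefore find $\omega\in\operatorname{supp}\bp'$, a closed ball $V\subset Q$ on which $\omega^0$ is an embedding, and a compact set $T\subset\operatorname{int}V$ of positive measure with $\omega^0(T)\subset\mathcal B$. If $k<d$, we can also require that $\omega^0(T)$ consist of regular points in one Pesin block of stable dimension $d-k$.

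As $\omega\in\operatorname{supp}\bp'$, there are $\ell_i\to\infty$ with $\omega^0_{\ell_i}\to\omega^0$ in $C^1$. We claim that
$$\liminf_i\Leb\big((\omega^0_{\ell_i})^{-1}\mathcal B\big)>0,$$
which contradicts \eqref{tozero}.

If $k=d$, then for large $i$ the maps $\omega^0_{\ell_i}|_V$ are embeddings with Jacobian bounded below. The images of $\Leb|_V$ under them have uniformly bounded densities and converge weakly to $\omega^0_*(\Leb|_V)$. So they converge on every Borel set, in particular on $\mathcal B$, and the claim follows.

If $k<d$, the tangent spaces of $\omega^0(V)$ contract exponentially in the past. Along $\omega^0(T)$ they are thus the unstable spaces, which are transverse to the stable spaces. Stable manifolds of points of $\mathcal B$ lie in $\mathcal B$, so the claim follows from (AC).
\end{proof}

\section{Examples}\label{secex}

Products of an Anosov map with a surface map having an attracting cycle of saddle connections appear in \cite{B2,BB}. Our first two examples are variations on this idea.

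\subsection{An attracting cycle on the sphere}

The vector field
$$\dot u=u(-z-v^2+2u^2v^2),\qquad\dot v=v(z-u^2+2u^2v^2),\qquad\dot z=u^2-v^2+2u^2v^2z$$
is tangent to $\mathbb S^2=\{u^2+v^2+z^2=1\}$. The poles $b_\pm=(0,0,\pm1)$ are saddles with eigenvalues $1$ and $-1$. The four points with $|uv|=\frac12$ are also equilibria, and they lie on $\{z=0\}$. Let $h_T$ be the time-$T$ map, $T>0$.

\begin{lemma}\label{sphere}
The ergodic measures of $h_T$ are the Dirac masses at these six points. For a.e.\ $b$ we have $\nu_b^n\to\frac12(\delta_{b_+}+\delta_{b_-})$ and $\limsup_n\frac1n\log\|d_bh_T^n\|\leq0$.
\end{lemma}

\begin{proof}
We have $\frac{d}{dt}(uv)=-uv\,(u^2+v^2-4u^2v^2)$, so $|uv|$ strictly decreases where $0<|uv|<\frac12$. On $\{u=0\}$ we have $\dot z=-v^2$, and on $\{v=0\}$ we have $\dot z=u^2$. So the six equilibria are the only recurrent points.

If $0<|uv|<\frac12$ at $b$, it follows that each measure in $p\omega(b)$ has the form $m\delta_{b_+}+(1-m)\delta_{b_-}$. The function $\log|u\circ h_T|-\log|u|$ is the integral of the polynomial $\dot u/u$ along an orbit segment. So it extends continuously to $\mathbb S^2$, with value $\mp T$ at $b_\pm$. Its Birkhoff sums at $b$ are bounded above, since $|u|\leq1$. Hence $m\geq\frac12$. The same argument with $v$ gives $m\leq\frac12$.

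Finally, $G_1(\mu)$ is null for an atomic $\mu$, so the last claim follows from Theorem \ref{volume}.
\end{proof}

Below, $A$ is the automorphism $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ of $\mathbb T^2$, and $c_A$ is its positive exponent.

\subsection{Proof of Theorem \ref{counter}}

Let $(\varphi^t)$ be the geodesic flow on the unit tangent bundle $Y$ of a closed surface of curvature $-1$. Choose a metric on $Y$ for which the unstable, flow and stable directions are orthogonal and are scaled by $e^t$, $1$ and $e^{-t}$. On $\mathbb S^2$ let $h:=h_1$ and $\beta^\pm:=z(z\pm1)/2$. So $\beta^\pm$ equals $1$ at $b_\pm$ and vanishes at the other five equilibria. Define a $C^\infty$ diffeomorphism of $\mathbb S^2\times Y\times Y$ by
$$F(b,y,y'):=\big(h(b),\ \varphi^{\beta^+(b)}(y),\ \varphi^{\beta^-(b)}(y')\big).$$
Let $f$ be the product of $F$ with $k-2$ copies of $A$.

Let $\beta^\pm_n$ be the Birkhoff sums of $\beta^\pm$ under $h$. By Lemma \ref{sphere}, $\beta^\pm_n(b)/n\to\frac12$ for a.e.\ $b$. The derivative $dF^n$ preserves the stable and unstable line bundles of the two copies of $Y$, and scales them by $e^{\pm\beta^+_n}$ and $e^{\pm\beta^-_n}$. It also preserves their orthogonal complement, which is spanned by $T\mathbb S^2$ and the two flow directions. There its norm is $O(\sum_{\ell\leq n}\|d_bh^\ell\|)$, which is subexponential for a.e.\ $b$. So at a.e.\ point the $k$ largest singular values of $df^n$ grow at the rates $c_A$ ($k-2$ times) and $\frac12$ (twice). This proves (1).

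An ergodic measure $\nu$ of $f$ is carried by the fiber over an equilibrium.
\begin{itemize}
\item Over a pole, $F$ acts on $Y\times Y$ as $\varphi^1\times\mathrm{Id}$ or $\mathrm{Id}\times\varphi^1$. Counting the saddle, $\nu$ has exactly $k$ positive exponents, with sum $2+(k-2)c_A$. Ruelle's inequality in the fiber gives $h_\nu(f)\leq1+(k-2)c_A$.
\item Over the other equilibria, $F$ acts on $Y\times Y$ as the identity, so $h_\nu(f)\leq(k-2)c_A$. Here $\nu$ has at most $k$ positive exponents, and if it has $k$, their sum exceeds $(k-2)c_A$.
\end{itemize}
So \eqref{conj} fails for every $\nu$.

If there were a generalized $u$-Gibbs measure over $k$-disks, there would be an ergodic one, by Lemma \ref{Gk}. Some unstable $k$-disk would then meet one of the six fibers in a set of positive $k$-volume, and would be tangent to that fiber at a density point. But the vectors tangent to the fiber which contract exponentially in the past form a space of dimension at most $k-1$. This proves (2). \qed

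\subsection{The hypothesis on $\kappa_k$ is strictly weaker}\label{strict}

Let $k\geq2$ and $T>kc_A$, and let $f$ be the product of $h_T$ with $k$ copies of $A$. By Lemma \ref{sphere}, at a.e.\ point all exterior powers of $df^n$ grow at a rate at most $kc_A$. For $m\geq2$ the term subtracted in the definition \eqref{lambda} of $\lambda_m$ is at least the average of $\frac1p\log\|dh_T^p\|$ along the orbit, which tends to $T$. Hence $\lambda_m\leq kc_A-T<0$ a.e.

On the other hand, let $E^u$ and $E^s$ be the unstable and stable bundles of the toral factor. For a.e.\ $x$ and every $k$-plane $H$ transverse to $T\mathbb S^2\oplus E^s$, the planes $H_\ell$ approach $E^u$, again by Lemma \ref{sphere}. So $\kappa_k=c_A>0$ a.e.

\subsection{The constant $1/r$}\label{sharp}

Let $r\geq2$ be an integer. Burguet \cite{B1} constructs a $C^r$ interval map $h$, with $L:=\log\|h'\|_\infty>0$, and a set $E$ of positive measure with the following properties: at every point of $E$ the Lyapunov exponent is $L/r$, and the empirical measures converge to the Dirac mass at a fixed point.

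Given $\eta>0$, extend $h$ to a $C^r$ map of a circle with $|h'|\leq e^{L+\eta}$. Let $f$ be the product of $h^m$ with multiplication by $\lceil e^{m(L+\eta)}\rceil$ on $\mathbb T^{k-1}$. On $E\times\mathbb T^{k-1}$ we have $\kappa_k\geq\lambda_k=mL/r$, while $R(f)\leq m(L+\eta)+\log2$. Given $c<1/r$, we thus have $\kappa_k>cR(f)$ on this set when $\eta$ is small and $m$ is large.

Every limit measure $\mu$ of a point of this set is carried by a single fiber, which has zero volume. Since $k$ is the dimension of the manifold, $G_k(\mu)$ is null. So Theorem \ref{main} fails with $cR(f)$ in place of $\gamma$.

\end{document}
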